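# Dynamic Spanning Forest with Worst-Case Update Time: Deterministic, Expander-Free, and $n^{o(1)}$-Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an elementary deterministic algorithm that maintains a spanning forest under edge insertions and deletions, with $O(m^{1+o(1)})$ preprocessing time and $n^{o(1)}$ worst-case update time. This implies both main theorems of [Nanongkai and Saranurak STOC'17], which give a Monte Carlo bound of $O(n^{0.4+o(1)})$ and a Las Vegas bound of $O(n^{0.49305+o(1)})$ against adaptive adversaries. With one more line, the algorithm maintains a minimum spanning forest.

Earlier proofs of such bounds rest on expanders. Ours needs only Euler tours and balanced search trees. It applies one local rule, which turns stars into paths, a fixed number of times and stores every intermediate graph. The lightest edge of the last graph identifies a replacement edge.

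## 1 Introduction

A *dynamic spanning forest* (SF) algorithm keeps a spanning forest $F$ of a changing undirected graph $G$, so that $F$ has one tree for each connected component. It has three operations.

- **Preprocess**$(G)$: read the initial graph and report a spanning forest.
- **Insert**$(u,v)$: add the edge $uv$ and report how the forest changes.
- **Delete**$(u,v)$: remove the edge $uv$ and report how the forest changes.

We write $n$ for the number of vertices and $m$ for the initial number of edges. The notation $\tilde O$ suppresses factors polylogarithmic in $n$.

Polylogarithmic *amortized* update time has been known since the 1990s [HK99, HLT01]. For *worst-case* time, which bounds every single update, the $O(\sqrt n)$ bound of [Fre85, EGIN97] stood for two decades. Kapron, King and Mountjoy [KKM13] made it polylogarithmic, but their algorithm may err, and it assumes that the updates do not depend on the reported forest. An adversary free of this restriction is called *adaptive*.

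Nanongkai and Saranurak [NS17] and, independently, Wulff-Nilsen [Wul17] obtained the first polynomial improvements against adaptive adversaries. The main theorems of [NS17] give two algorithms, each with preprocessing time $O(m^{1+o(1)})$. The first takes $O(n^{0.4+o(1)})$ time per update and is correct with high probability. The second is always correct and takes $O(n^{0.49305+o(1)})$ time per update with high probability.

The update time later fell to $n^{o(1)}$, first with randomization [NSW17] and then without it [CGL+20]. The expander hierarchy [GRST21] gave a simpler deterministic algorithm for connectivity queries. Recently, Meierhans and Probst Gutenberg [MP25] reached polylogarithmic time with a Las Vegas algorithm, and with Yeh [MPY26] they extended this bound to minimum spanning forests.

Each of these results against adaptive adversaries relies on expanders. The closest to ours in simplicity is [MP25]. It combines a near-linear-time expander decomposition, worst-case expander pruning, and a hierarchy of contracted graphs that is rebuilt in the background. Its deterministic variant replaces the first two tools by a low-congestion embedding, again computed by expander techniques.

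**Our Contributions.** We show that the theorems of [NS17] can be proved without any of these tools.

**Theorem 1.1.** *Dynamic SF has a deterministic algorithm with $O(m^{1+o(1)})$ preprocessing time and $n^{o(1)}$ worst-case update time, on update sequences of any length. Every update after the first takes $2^{O(\log^{2/3}n)}$ time.*

The guarantees hold on every update sequence, however it is chosen, so both theorems of [NS17] follow. The first update is special only when $m=n^{o(1)}$, in which case it finishes the preprocessing. The same proof handles weights.

**Theorem 1.2.** *The bounds of Theorem 1.1 also hold for maintaining a minimum spanning forest.*

The contribution is the proof: deterministic $n^{o(1)}$ update time is known from [CGL+20], and the randomized algorithms of [MP25, MPY26] are faster. Our proof of Theorem 1.1 assumes only textbook facts about balanced search trees. It computes no flows or sparse cuts, needs no reduction to sparse or bounded-degree graphs, and never rebuilds.

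**Origins of the ideas.** Euler tour trees of large degree are due to Henzinger and King [HK99]. Contracting a graph along a balanced hierarchy on its spanning forest goes back to Frederickson [Fre85]. Alternating contraction with edge sparsification is the framework of [MP25, MPY26].

Our rule borrows three ideas from other areas. Replacing a star by a path is the *linearization* step for overlay networks [ORS07]. Grouping a node's neighbors by the first digit in which their names differ from its own comes from prefix routing [PRR97]. Gaining one digit of agreement per round by combining members of a group is the idea of the parity-learning algorithm of Blum, Kalai and Wasserman [BKW03]. We know of no earlier use of this combination for dynamic spanning forests.

## 2 Overview

Call an edge *crossing* if its endpoints lie in different trees of $F$. After a tree edge is deleted, the task is to find a crossing edge or to learn that there is none.

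An Euler tour tree of degree about $k$ represents each tree of $F$ by a rooted tree of height at most $L\approx\log_k n$. An edge crosses exactly when its endpoints have different roots. Adding or removing an edge of $F$ changes only $\tilde O(k)$ parent pointers.

**A first attempt.** Move both endpoints of every edge to their parents and discard loops. After $L$ rounds, only the crossing edges remain. If we store all the intermediate graphs, an edge update is cheap. However, changing the parent of a node moves every edge at that node, and there may be very many.

**The repair.** We allow only a few edges at each node to use its parent pointer. Fix an order on the edges, orient them, and name the nodes by strings of $L$ digits in base $k$. Group the edges leaving $v$ by the position and value of the first digit in which the other endpoint differs from $v$. There are at most $Lk$ groups.

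In each group, only the lightest edge moves to the parent of $v$. Every other edge moves its endpoint $v$ along the preceding edge of the group. This rule has three properties.

1. *The lightest crossing edge is preserved.* Edges slide only along lighter edges, and the edges lighter than this one do not cross.
2. *Every edge soon moves up or disappears.* Each slide makes its endpoints agree in at least one more digit. As a result, $O(L^2)$ rounds bring all endpoints to roots.
3. *Changes spread slowly.* In one round, an edge affects only itself and its successor, and a pointer affects at most $Lk$ edges.

An update therefore costs $\tilde O(k^2)\cdot 2^{O(L^2)}$. Already $L=6$ and $k=\Theta(n^{1/6})$ give $\tilde O(n^{1/3})$. Taking $L\approx\log^{1/3}n$ gives Theorem 1.1.

**Organization.** Section 3 recalls Euler tour trees and fixes the parameters. Section 4 defines the rule and proves the first two properties. Section 5 proves the third. Section 6 derives Theorems 1.1 and 1.2.

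## 3 Preliminaries

We work on a RAM with $\Theta(\log n)$-bit words. The graph $G$ is simple, has the fixed vertex set $V=\{0,\dots,n-1\}$, and is initially given as a list of edges. Every table is stored as a balanced search tree of its non-default entries. It therefore needs no initialization, and an access takes $O(\log n)$ worst-case time.

### 3.1 ET Tree

A *link* adds an edge between two trees of a forest, and a *cut* removes a forest edge.

**Theorem 3.1 (ET trees [HK99, Tar97]).** *There is a number $N=O(n)$ such that the following holds for every integer $k\ge2$. An initially edgeless forest $F$ on $V$ can be represented, under links and cuts, by a collection of rooted trees with these properties.*

1. *The nodes have distinct names in $\{0,\dots,N-1\}$, and each tree has height at most $\lceil\log_k N\rceil$.*
2. *Each vertex $v\in V$ is the node named $v$. Two vertices have the same root if and only if they are connected in $F$.*
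3. *Initialization takes $\tilde O(1)$ time. A link or cut takes $\tilde O(k)$ deterministic worst-case time, and hence changes $\tilde O(k)$ parent pointers.*

Appendix A recalls the standard construction.

### 3.2 Names and Parents

Set
$$L=\big\lceil(\log_2N)^{1/3}\big\rceil,\qquad k=2^{L^2},\qquad R=L(L+1).$$
Then $k^L\ge N$. So the ET trees have height at most $L$, and every name can be written as a string in $X=\{0,\dots,k-1\}^L$. We call all elements of $X$ *nodes*. Each fits in $O(1)$ words.

A *parent function* is any map $p:X\to X$, and its fixed points are *roots*. We call $p$ *shallow* if the $L$-fold iterate $p^L(x)$ is a root for every $x$. In that case we write $r(x)=p^L(x)$, so that $r(p(x))=r(x)$. The *depth* of $x$ is the least $d\ge0$ with $p^d(x)=r(x)$.

The ET trees define a shallow parent function, in which tree roots and unused names point to themselves.

## 4 Rewiring

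A *labeled graph* $H$ is a finite set of arcs $v\to u$, each with a *tail* $v\in X$, a *head* $u\in X\setminus\{v\}$, and a *label*. Parallel arcs are allowed. The labels are distinct elements of a totally ordered set, and a smaller label means a *lighter* arc.

The *agreement* of an arc is the length of the longest common prefix of its endpoints. It lies in $\{0,\dots,L-1\}$. Two arcs are in the same *bucket* if they have the same tail and the same agreement $a$, and their heads have the same $(a+1)$-st digit. Two facts are immediate:

- Each node is the tail of at most $Lk$ buckets.
- In a bucket of agreement $a$, all heads share their first $a+1$ digits.

**Definition 4.1 (Rewiring).** Let $p$ be a parent function. The labeled graph $\Phi_p(H)$ is obtained by treating all buckets of $H$ simultaneously as follows.

> Let the arcs of the bucket be $v\to u_1,\ \dots,\ v\to u_s$, from lightest to heaviest.
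>
> **Lift:** replace $v\to u_1$ by $u_1\to p(v)$.
>
> **Slide:** for $i=2,\dots,s$, replace $v\to u_i$ by $u_{i-1}\to u_i$.

The replacement of an arc is called its *image* and inherits its label. Images that are loops are discarded.

For example, with three decimal digits, the arcs from $123$ to $157$, $150$ and $159$ lie in one bucket. If they form the whole bucket, in this order, their images are $157\to p(123)$, $157\to150$ and $150\to159$. Note that a lift reverses the direction of the arc.

For the rest of this section, fix a shallow $p$ and write $\Phi=\Phi_p$. An arc $v\to u$ *crosses* if $r(v)\ne r(u)$. Let $\mu(H)$ be the smallest label of a crossing arc of $H$. The minimum of the empty set is $\infty$.

**Theorem 4.2.** *The smallest label in $\Phi^R(H)$ equals $\mu(H)$.*

The proof consists of two lemmas. The first says that a round preserves the answer.

**Lemma 4.3.** $\mu(\Phi(H))=\mu(H)$.

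*Proof.* Consider an arc $v\to u$ with label at most $\mu(H)$. Its image joins $u$ to a node $v'$. Either $v'=p(v)$, or $v'$ is the head of a strictly lighter arc $v\to v'$. Such an arc has label less than $\mu(H)$, so it does not cross. In both cases $r(v')=r(v)$.

Hence an arc with label at most $\mu(H)$ crosses if and only if its image does. A crossing image is not a loop, so it is not discarded. ∎

The second says that $L+1$ rounds gain one level.

**Lemma 4.4.** *Let $d\ge1$. If all endpoints of arcs in $H$ have depth at most $d$, then all endpoints of arcs in $\Phi^{L+1}(H)$ have depth at most $d-1$.*

*Proof.* Call a node *high* if its depth is at most $d-1$. By Definition 4.1,

$$\text{each endpoint after a round is an old head or the parent of an old tail.}\tag{1}$$

So in every round all endpoints have depth at most $d$, and their parents are high.

Take an arc of $\Phi^L(H)$ and follow its label through the $L$ rounds. Each slide increases its agreement, because the heads in a bucket of agreement $a$ share $a+1$ digits. Agreements lie in $\{0,\dots,L-1\}$, so at least one of the $L$ rounds was a lift. A lift makes the head high, and a slide does not change the head. Thus every head in $\Phi^L(H)$ is high.

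By (1), after one more round every endpoint is high. ∎

*Proof of Theorem 4.2.* All nodes have depth at most $L$. Applying Lemma 4.4 for $d=L,\dots,1$ shows that all endpoints in $\Phi^R(H)$ are roots. There are no loops, so every arc of $\Phi^R(H)$ crosses. Its smallest label is therefore $\mu(\Phi^R(H))$, which equals $\mu(H)$ by Lemma 4.3. ∎

## 5 Crossing Arc Oracle

We now maintain $\mu(H)$ while both $H$ and $p$ change. We assume that $H$ has at most $n^2$ arcs and that labels can be stored and compared at constant cost.

**Definition 5.1 (Crossing arc oracle).** A crossing arc oracle holds a labeled graph $H$, initially empty, and a parent function $p$, initially the identity. It supports the following operations.

- $\mathsf{insert}(e)$ and $\mathsf{delete}(e)$: add or remove the arc $e$.
- $\mathsf{set\_parent}(v,w)$: set $p(v)=w$. The resulting function need not be shallow.
- $\mathsf{lightest}()$: return $\mu(H)$, provided that $p$ is currently shallow.

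**Theorem 5.2.** *There is a deterministic crossing arc oracle with $\tilde O(1)$ initialization time and $\tilde O(k\,3^R)$ worst-case time per operation.*

The oracle stores $p$ and the graphs $H_t=\Phi_p^t(H)$ for $t=0,\dots,R$. These graphs are defined for every $p$, shallow or not, and each has at most $|H|$ arcs. For $t<R$, we keep $H_t$ in a balanced search tree ordered first by bucket and then by label. We keep $H_R$ in a balanced search tree ordered by label.

An *edit* is the insertion or deletion of one arc.

**Lemma 5.3.** *Let $t<R$.*

1. *With $p$ fixed, an edit to $H_t$ changes $\Phi_p(H_t)$ by at most $3$ edits, which can be found in $\tilde O(1)$ time.*
2. *With $H_t$ fixed, changing one value $p(v)$ changes $\Phi_p(H_t)$ by at most $2Lk$ edits, which can be found in $\tilde O(Lk)$ time.*

*Proof.* The image of an arc is determined by the arc and its predecessor in the bucket. If there is no predecessor, it is determined by the arc and the parent of its tail.

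(1) Inserting or deleting an arc $e$ adds or removes the image of $e$, which takes at most one edit. The only other arc whose predecessor changes is the successor of $e$, if there is one. Replacing its image takes at most two edits. The search tree gives both neighbors of $e$.

(2) Only the lightest arc in each bucket with tail $v$ uses $p(v)$. We search for each of these at most $Lk$ arcs and replace its image, using at most two edits. ∎

*Proof of Theorem 5.2.* Initially every $H_t$ is empty. To answer $\mathsf{lightest}()$, return the smallest label in $H_R$. This is correct by Theorem 4.2.

Suppose an operation changes $(H,p)$ to $(H',p')$, and let $H'_t=\Phi_{p'}^t(H')$. For $t=0,\dots,R$ in turn, we obtain a list of $c_t$ edits that turns $H_t$ into $H'_t$. The first list has length $c_0\le1$.

Given the list for $t<R$, apply its edits to $H_t$ one at a time. Lemma 5.3(1), used with the old function $p$, produces at most $3c_t$ edits that turn $H_{t+1}=\Phi_p(H_t)$ into $\Phi_p(H'_t)$. If $p'\ne p$, Lemma 5.3(2) produces at most $2Lk$ more, which turn $\Phi_p(H'_t)$ into $\Phi_{p'}(H'_t)=H'_{t+1}$. Together they form the next list. Finally, apply the last list to $H_R$.

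We have $c_{t+1}\le3c_t+2Lk$, and so by induction
$$c_t+Lk\le3^t(1+Lk).$$
The total time is $\sum_{t=0}^R\tilde O(c_t+Lk)=\tilde O(k\,3^R)$. ∎

## 6 Deterministic Dynamic SF with $n^{o(1)}$ Update Time

### 6.1 Handling Updates

**Lemma 6.1.** *Starting from the edgeless graph, a spanning forest can be maintained deterministically with $\tilde O(1)$ initialization time and worst-case update time $\tau=2^{O(\log^{2/3}n)}$.*

*Proof.* Keep $F$ in the ET trees of Theorem 3.1, and keep a crossing arc oracle. For each edge $uv$ of $G$ with $u<v$, the oracle holds the arc $u\to v$ with label $(u,v)$. Labels are ordered lexicographically.

After each link or cut, pass all changed parent pointers to the oracle by $\mathsf{set\_parent}$. At every query, $p$ is then the shallow parent function of the ET trees. So an arc of $H$ crosses exactly when its edge joins two different trees of $F$. The update procedure is as follows.

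> **Algorithm 1: inserting or deleting an edge $e$.**
>
> 1. Insert or delete the arc of $e$ in the oracle.
> 2. If $e$ is being deleted and $e\in F$, cut $e$.
> 3. Call $\mathsf{lightest}()$. If it returns a label $(u,v)$, link the edge $uv$.
> 4. Report the changes to $F$.

*Correctness.* Suppose that $F$ was a spanning forest before the update, and consider the start of Step 3. After an insertion, only $e$ can cross. After the deletion of a non-tree edge, no edge crosses. After the deletion of a tree edge, every crossing edge joins the two pieces of the tree that was cut. In each case, linking one crossing edge, if there is one, leaves a spanning forest.

*Running time.* There is at most one cut and one link, so there are $\tilde O(k)$ oracle operations. By Theorem 5.2, the total time is
$$\tilde O(k^2\,3^R)=\tilde O\big(4^{L^2}\,3^{L(L+1)}\big)=2^{O(\log^{2/3}n)}.$$
This bound does not depend on the number of earlier updates. ∎

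### 6.2 Preprocessing

*Proof of Theorem 1.1.* Let $m_0=2^{\log^{3/4}n}$.

If $m\ge m_0$, insert the initial edges one at a time using Lemma 6.1. Here $\log^{2/3}n\le\log^{8/9}m$, so this takes $O(m\tau)=O(m^{1+o(1)})$ time.

If $m<m_0$, compute a spanning forest $F_0$ from the edge list in $O(m\log m)$ time and report it. Postpone the insertions until the first update arrives. Then insert the edges of $F_0$ before all the others, so that the maintained forest is exactly $F_0$, and process the update. This takes $O(m_0\tau)=n^{o(1)}$ time.

All other updates take time at most $\tau$ by Lemma 6.1. ∎

### 6.3 Minimum Spanning Forest

*Proof of Theorem 1.2.* Give an edge $uv$ of weight $w$ the label $(w,u,v)$. We maintain the unique minimum spanning forest for the lexicographic order of these labels. Algorithm 1 already handles deletions correctly, since it links the lightest replacement edge.

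For insertions, also keep $F$ in the dynamic trees of Sleator and Tarjan [ST83]. These support link, cut, connectivity queries, and finding the heaviest edge on a tree path, each in $O(\log n)$ worst-case time. Add one line to Step 2:

> If $e$ is being inserted and its endpoints are connected in $F$, cut the heaviest edge $f$ on the tree path between them, leaving its arc in the oracle.

Before the insertion, $f$ was the lightest edge between the two resulting pieces. So Step 3 links the lighter of $e$ and $f$, which is the correct change to the minimum spanning forest. In Section 6.2, compute $F_0$ by Kruskal's algorithm. The time bounds are unchanged. ∎

## A Omitted Proof

*Proof of Theorem 3.1.* In each tree of $F$, replace every edge $uv$ by the two arcs $(u,v)$ and $(v,u)$, and add a loop $(v,v)$ at every vertex. Write an Euler tour of this digraph as a list of arcs, starting anywhere. The lists have fewer than $3n$ items in total, and a table locates each item.

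A list can be rotated by one split and one concatenation. Links and cuts then take $O(1)$ splits and concatenations each:

- To link $uv$, rotate the two lists into lists $A$ and $B$ that start with $(u,u)$ and $(v,v)$, respectively. Form the list $A,(u,v),B,(v,u)$.
- To cut $uv$, rotate its list into the form $(u,v),B,(v,u),A$. Keep $A$ and $B$ as separate lists.

Store each list in the leaves of a $(k,2k)$-tree. In such a tree all leaves have the same depth, and each internal node has between $k$ and $2k$ children, except that the root may have as few as two. A one-item list is a single node. These trees support splitting at a given leaf and concatenation in $O(k\log n)$ worst-case time [Meh84, Section III.5]. Identify the vertex $v$ with the leaf $(v,v)$, which is never destroyed. Two vertices then share a root exactly when they are connected in $F$.

There are fewer internal nodes than leaves, apart from $O(\log n)$ temporary nodes during an operation. So $N=O(n)$ names suffice, independently of $k$, if freed names are reused. A tree of height $h\ge1$ has at least $2k^{h-1}$ leaves. Hence $k^{h-1}<N$ and $h\le\lceil\log_kN\rceil$.

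Initially every vertex is a one-node tree. We take this as the default table entry, so initialization takes $\tilde O(1)$ time. ∎
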